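\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\R{\mathbb{R}}
\def\A{\mathcal{A}}
\def\U{\mathcal{U}}
\def\K{\mathcal{K}}
\def\W{\mathcal{W}}
\def\LL{\mathcal{L}}
\def\e{\varepsilon}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}{Corollary}[section]

\begin{document}

\title{On Salem Sets among Dynamically Defined Cantor Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 28A80, 42A38, 37C30}
\keywords{Cantor sets, Salem sets, Fourier dimension, transfer operators}

\begin{abstract}
We prove that almost every $C^\infty$ dynamically defined Cantor set, in the sense of prevalence, is a Salem set: if its dimension is $\delta$, then the Fourier transform of its Hausdorff measure is $O(|\xi|^{-\delta/2+\e})$ for every $\e>0$. The same argument shows that typical transfer operators on Cantor sets have the high frequency spectral gap predicted by Dolgopyat--Pollicott and Faure--Weich.
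\end{abstract}

\maketitle

\section{Introduction and Main results}\label{sec:intro}

Decay of Fourier transforms of measures on Cantor sets plays a role in harmonic analysis \cite{Mat,Sal}, metric number theory \cite{JS,Kau1}, and scattering theory \cite{BD}. The \emph{Fourier dimension} of a compact set $C\subset\R$ is the supremum of those $\alpha\in[0,1]$ for which $C$ carries a probability measure $\mu$ with
$$
\widehat\mu(\xi)=\int e^{-i\xi x}\,d\mu(x)=O(|\xi|^{-\alpha/2}).
$$
It never exceeds $\dim_HC$, and $C$ is called a \emph{Salem set} if the two dimensions coincide. Salem sets are known to come from random constructions \cite{Bl,Kah,Sal} and from Diophantine approximation \cite{Kau2}. Can a Cantor set generated by finitely many smooth contractions be a Salem set? To the best of our knowledge this problem has remained open; see \cite{Sah} for a survey of the area.

Let us fix the setting. Put $I=[0,1]$ and $\A=\{1,\dots,m\}$, $m\ge2$. Let $\U$ be the open subset of $C^\infty(I)^m$ formed by the systems $f=(f_a)_{a\in\A}$ such that
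$$
0<|f_a'|<1,\qquad f_a(I)\subset(0,1),\qquad f_a(I)\cap f_{a'}(I)=\emptyset\ \text{ for }a\ne a'.
$$
For a word $w=w_1\dots w_n$ write $f_w=f_{w_1}\circ\dots\circ f_{w_n}$. The \emph{dynamically defined Cantor set} generated by $f$ is $C_f=\bigcap_n\bigcup_{|w|=n}f_w(I)$. If $\delta=\dim_HC_f$, then the $\delta$-dimensional Hausdorff measure of $C_f$ is positive and finite \cite[Chapter 5]{Fal}. We denote its normalized restriction to $C_f$ by $\mu_f$.

In the affine case the Fourier dimension can vanish, as it does for the middle-third Cantor set. Solomyak \cite{So} showed that self-similar measures have power Fourier decay for typical contraction ratios. For non-linear systems, power decay was established for continued fractions in \cite{Kau1,JS}, for Schottky groups in \cite{BD}, and for general systems that are not conjugate to linear ones in \cite{SS,AHW1,BS}. The exponents obtained there fall short of $\delta/2$. Ekstr\"om \cite{Ek} proved that a set of dimension $\delta$ has a $C^r$-diffeomorphic image of Fourier dimension at least $\delta/r$. This yields Salem sets with $C^1$ generators, but the bound is not optimal for any $r>1$.

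Here we show that among $C^\infty$ systems the Salem property not only occurs, but is typical. To make this precise, fix $\psi\in C^\infty(\R)$ supported in $[0,4]$ with $\psi(y)=y$ on $[1,3]$. Fix also a probability density $\chi\in C^\infty(\R)$ supported in $[-1,1]$ with $\chi(0)>0$. Let $t_{a,j,h}$ be independent random variables with density $\chi$, and set
\begin{equation}\label{e.g}
g_a(x)=\sum_{j\ge1}2^{-j^2}\sum_{h=-2}^{2^j}t_{a,j,h}\,\psi(2^jx-h),\qquad a\in\A.
\end{equation}
The values of $g=(g_a)_{a\in\A}$ form a compact subset of $C^\infty(I)^m$. We say that a property holds for \emph{almost every} element of an open set $\mathcal V\subset C^\infty(I)^m$ if for every $f^0\in C^\infty(I)^m$ the probability that $f^0+g$ belongs to $\mathcal V$ and fails to have the property is zero. Such a property is prevalent in $\mathcal V$ in the sense of \cite{HSY}.

\begin{Theorem}\label{t.1}
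For almost every $f\in\U$ the following holds, with $\delta=\dim_HC_f$. For every $\e>0$,
$$
\widehat{\mu_f}(\xi)=O(|\xi|^{-\delta/2+\e})\quad\text{as }|\xi|\to\infty.
$$
In particular, $C_f$ is a Salem set.
\end{Theorem}

Since $g$ falls into any given neighborhood of zero with positive probability, we get

\begin{Corollary}\label{c.1}
Every system in $\U$, for example an affine one, can be approximated in the $C^\infty$ topology by systems that generate Salem sets.
\end{Corollary}

Theorem \ref{t.1} also has a consequence for arithmetic sums.

\begin{Corollary}\label{c.2}
Almost every $f\in\U$ has the property that $Leb(K+C_f)>0$ for all compact sets $K\subset\R$ with $\dim_HK+\dim_HC_f>1$.
\end{Corollary}

\begin{Remark}
Gorodetski and Northrup \cite{GN} proved positivity of $Leb(K+C_\lambda)$ for almost all parameters in monotone one-parameter families of nearly affine Cantor sets; see \cite{DG} for non-linear families. There the exceptional set depends on $K$. The recent theorem of Algom, Rodriguez Hertz, and Wang \cite{AHW2} applies to every non-linear system, but requires the second summand to be self-conformal or Ahlfors regular. Corollary \ref{c.2} uses infinitely many parameters, and in return one exceptional set serves all $K$.
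\end{Remark}

Square root cancellation is also expected for transfer operators. Given $f\in\U$, real valued $\varphi,\tau\in C^\infty(I)^m$, and $b\in\R$, consider the operator
$$
\LL_bu=\sum_{a\in\A}e^{\varphi_a+ib\tau_a}\,u\circ f_a
$$
on $C^1(I)$, with the norm $\|u\|_{C^1}=\sup|u|+\sup|u'|$. Define Birkhoff sums and pressure by
$$
\varphi_w=\sum_{p=1}^{|w|}\varphi_{w_p}\circ f_{w_{p+1}\dots w_{|w|}},\qquad
P(\varphi)=\lim_{n\to\infty}\frac1n\log\sum_{|w|=n}\sup_I e^{\varphi_w}.
$$
The spectral radius of $\LL_0$ is $e^{P(\varphi)}$. Under a non-integrability condition, Dolgopyat's method \cite{Do,Na} improves this by a small fixed factor for all large $|b|$. Explicit improvements were found in \cite{FW} and, for expanding circle maps, in \cite{Ts}. Faure and Weich \cite{FW}, following Dolgopyat and Pollicott \cite{DP}, conjectured that for a generic system the upper limit of the spectral radius as $|b|\to\infty$ equals $e^{P(2\varphi)/2}$. We prove the conjectured upper bound.

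\begin{Theorem}\label{t.2}
{\rm (a)} Fix $f\in\U$ and $\varphi\in C^\infty(I)^m$. For almost every $\tau\in C^\infty(I)^m$ and every $\e>0$ there is $b_0$ such that
\begin{equation}\label{e.gap}
\|\LL_b^n\|_{C^1\to C^1}\le|b|^{1+\e}\,e^{n\left(\frac12P(2\varphi)+\e\right)}\quad\text{for all }n\ge0,\ |b|\ge b_0.
\end{equation}
{\rm (b)} For almost every $f\in\U$ the same conclusion holds with $\tau_a=\log|f_a'|$ and $\varphi=\sigma\tau$, for all $\sigma\in\R$. The number $b_0$ can be chosen uniformly for $\sigma$ in a bounded set.
\end{Theorem}

Call $s\in\mathbb C$ a \emph{resonance} of $f$ if the equation $u=\sum_a|f_a'|^s\,u\circ f_a$ has a non-zero solution in $C^1(I)$. The function $P_f(\rho)=P(\rho\log|f'|)$ is strictly decreasing and vanishes at $\delta=\dim_HC_f$. Hence there are no resonances with $\mathrm{Re}\,s>\delta$, and part (b) gives

\begin{Corollary}\label{c.3}
For almost every $f\in\U$ and every $\e>0$, the resonances of $f$ in the half-plane $\mathrm{Re}\,s\ge\delta/2+\e$ form a bounded set.
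\end{Corollary}

\begin{Remark}
For Schottky groups, the gap in Corollary \ref{c.3} is the one conjectured by Jakobson and Naud \cite{JN}. Our perturbations have small supports, so our results say nothing about that conjecture, nor about real analytic or self-similar Salem sets. The exponent in Theorem \ref{t.1} is optimal. In Theorem \ref{t.2} we do not prove the matching lower bound for the spectral radius.
\end{Remark}

The starting point of the proof is the transversality argument of \cite{GN}, which builds on \cite{DGS,PeSo}. There the difference of two points of the Cantor set is differentiated in a parameter of the generators. The chain rule gives a sum along the orbits, and the direct effect of the parameter on the contractions dominates the terms caused by non-linearity. So the derivative is at least of the order of the relevant cylinder, and this is enough for a second moment estimate.

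We need moments of all orders, as in the random constructions of \cite{Kah}. So we must differentiate signed sums over $2k$ orbits, where the common sign of the main terms used in \cite{GN} is lost. Instead we choose a parameter that acts at exactly one step of one orbit. Localized parameters were used in related problems in \cite{Ts,Go}. The new point is that the collections of orbits with no suitable step can be counted precisely enough: almost every block in their codings occurs twice, so they can be compressed to half of their size by the scheme of Ziv and Lempel \cite{ZL}. This one half is the exponent in both theorems. Section \ref{sec:words} contains the counting statement, and Section \ref{sec:main} the rest of the proofs.

\section{Repetitions in collections of words}\label{sec:words}

Let $D\ge1$. A positive function $q$ on the set of finite words over $\A$, including the empty word, is a \emph{$D$-weight} if
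$$
q(uv)\le D\,q(u)q(v)\ \text{ for all }u,v,\qquad \sum_{|u|=n}q(u)\le D\ \text{ for all }n\ge0.
$$

Fix integers $k\ge1$, $\ell\ge2$, and consider a collection of words $\mathbf w=(w^1,\dots,w^{2k})$. A \emph{position} is a pair $(\nu,p)$ with $1\le\nu\le2k$ and $1\le p\le|w^\nu|$. Positions are ordered lexicographically. A position is \emph{late} if $p+\ell-1>|w^\nu|$; there are at most $2k\ell$ late positions. The \emph{$\ell$-word} of any other position is $w^\nu_p\dots w^\nu_{p+\ell-1}$.

Cut each $w^\nu$, starting from the left, into \emph{blocks} of length $\ell$ and a remainder of length less than $\ell$. We identify a block with its starting position. A block is \emph{unique} if no other position has the same $\ell$-word. The collection $\mathbf w$ is \emph{repetitive} if it has at most $2k\ell$ unique blocks.

\begin{Proposition}\label{p.count}
Let $q$ be a $D$-weight, and let $\mathcal R$ be the set of repetitive collections of total length at most $M$. Then
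$$
\sum_{\mathbf w\in\mathcal R}\ \prod_{\nu=1}^{2k}q(w^\nu)^{1/2}\le 2D^k(M+1)^{2k}\,m^{2k\ell(\ell+1)}\,\big(2D(M+1)\big)^{M/\ell}.
$$
\end{Proposition}

\begin{proof}
There are at most $(M+1)^{2k}$ choices of the lengths $|w^\nu|$. Fix one, and let $B\le M/\ell$ be the number of blocks. For a set $E$ of blocks of $\mathbf w$, let $Q(E)$ be the product of $q(u)/D$ over the $\ell$-words $u$ of the blocks in $E$. Each factor is at most one.

Let $E_-$ be the set of non-unique blocks whose $\ell$-word occurs at no earlier position. Let $E_+$ be the set of non-unique blocks whose $\ell$-word occurs at no later position. These sets are disjoint. Therefore
$$
\prod_\nu q(w^\nu)\le D^{2B+2k}Q(\text{all blocks})\le D^{2B+2k}Q(E_-)Q(E_+),
$$
and so
\begin{equation}\label{e.half}
\prod_\nu q(w^\nu)^{1/2}\le D^{B+k}\big(Q(E_-)+Q(E_+)\big).
\end{equation}

To sum $Q(E_-)$ over repetitive collections, record the following data:
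\begin{itemize}
\item the set of unique blocks (at most $2^B$ choices);
\item the letters in the unique blocks and in the remainders (at most $m^{2k\ell(\ell+1)}$ choices);
\item for each non-unique block, either the fact that it belongs to $E_-$, or the first position with the same $\ell$-word (at most $(M+1)^B$ choices).
\end{itemize}
These data and the $\ell$-words of the blocks in $E_-$ determine $\mathbf w$. Indeed, every letter that has not been specified is a copy of a letter at a known and strictly earlier position, so $\mathbf w$ can be recovered from left to right. For fixed data, the sum of $Q(E_-)$ over all contents of the blocks in $E_-$ is at most one, because $\sum_{|u|=\ell}q(u)/D\le1$. Hence
$$
\sum_{\mathbf w} Q(E_-)\le 2^B\,m^{2k\ell(\ell+1)}(M+1)^B.
$$
The same bound holds for $Q(E_+)$: record the last position with the same $\ell$-word, and recover $\mathbf w$ from right to left. Together with (\ref{e.half}) this proves the proposition.
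\end{proof}

\section{Proofs}\label{sec:main}

We first consider random systems $f=f^0+g$, as in Theorem \ref{t.1} and Theorem \ref{t.2}(b). The conclusions of the theorems define Borel sets, since $\delta$, $P_f$, $\widehat{\mu_f}(\xi)$, and $\|\LL_b^nu\|_{C^1}$ depend continuously on the data.

We call $j$ the \emph{level} of the coefficient $t_{a,j,h}$. The part of (\ref{e.g}) of level greater than $j_0$ tends to zero in $C^\infty$ as $j_0\to\infty$, uniformly in the coefficients. So if $f^0+g\in\U$, then for some $j_0$ the system remains in $\U$ under all changes of the coefficients of level greater than $j_0$. By Fubini's theorem we may fix the first $j_0$ levels and absorb them into $f^0$. Thus we assume that $f$ ranges over a compact convex set
$$
\K\subset\U,
$$
parameterized by the coefficients of level greater than $j_0$.

Below $\|\cdot\|$ is the supremum norm on $I$. Constants implicit in $\lesssim$ and $\asymp$ may depend on $\K$ and on fixed auxiliary parameters ($k$, $L$, $\e$, an order of differentiation $r$). They never depend on the words, the points, the coefficients, or the frequency.

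There are $0<\kappa<\theta<1$ and $\gamma>0$ such that for all $f\in\K$ we have $\kappa\le|f_a'|\le\theta$, and the intervals $f_a(I)$ are at least $\gamma$ apart. Consequently
\begin{equation}\label{e.sep}
\mathrm{dist}(f_u(I),f_v(I))\ge\gamma\kappa^n\quad\text{if }u\ne v,\ |u|=|v|=n.
\end{equation}
We will use bounded distortion in the form
\begin{equation}\label{e.dist}
\|(\log|f_w'|)^{(r)}\|\lesssim1,\qquad \|f_w^{(r)}\|\lesssim\min_I|f_w'|\qquad(r\ge1).
\end{equation}
This follows by induction on $r$. If the derivatives of orders $1,\dots,r$ of every $f_v$ are $O(\theta^{|v|})$, then the $r$-th derivative of the $p$-th term of the Birkhoff sum $\log|f_w'|$ is $O(\theta^{|w|-p})$. This gives the first bound, and exponentiation gives the second one up to order $r+1$.

In particular $\|f_{uv}'\|\asymp\|f_u'\|\,\|f_v'\|$, and hence $\sum_{|w|=n}\|f_w'\|^\rho\asymp e^{nP_f(\rho)}$. Thus
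\begin{equation}\label{e.weight}
w\mapsto\|f_w'\|^\rho e^{-|w|P_f(\rho)}\quad\text{is a $D$-weight,}
\end{equation}
with $D$ uniform for $f\in\K$ and $\rho$ in a bounded set.

To treat frequencies of size $R=2^N$, where $N$ is a large integer, set
$$
j=\lceil N^{1/3}\rceil,\qquad \ell=\left\lfloor\frac{j\log2}{2\log(1/\kappa)}\right\rfloor.
$$
For large $N$ we have
\begin{equation}\label{e.scales}
j>j_0,\qquad \ell\asymp N^{1/3},\qquad 2^{j^2}=R^{o(1)},\qquad \gamma\kappa^\ell>10\cdot2^{-j}.
\end{equation}
Freeze all the coefficients whose level is not $j$, and let $\mathbb E_j$ denote expectation over the coefficients of level $j$. Let $\bar f\in\K$ be the system obtained by setting the latter to zero, and put $\bar\delta=\dim_HC_{\bar f}$. We have $\|f_a-\bar f_a\|\lesssim2^{-j^2}$ and $\|f_a'-\bar f_a'\|\lesssim2^{j-j^2}$. Since the maps are contractions, it follows that for all words $w$
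\begin{equation}\label{e.close}
\|f_w-\bar f_w\|\lesssim2^{-j^2},\qquad \big\|\log|f_w'|-\log|\bar f_w'|\big\|\lesssim|w|\,2^{j-j^2}.
\end{equation}
Therefore $|f_w'(x)|\asymp\|\bar f_w'\|$ when $|w|=O(N)$, and
\begin{equation}\label{e.pressure}
|P_f(\rho)-P_{\bar f}(\rho)|\lesssim|\rho|\,2^{j-j^2},\qquad|\delta-\bar\delta|\lesssim2^{j-j^2}.
\end{equation}
The last bound uses that the slopes of $P_f$ are at most $\log\theta<0$.

Given a collection $\mathbf w$ and a point $x\in I$, assign to each position $(\nu,p)$ its letter $w_p^\nu$ and the point
$$
y_{\nu,p}=f_{w^\nu_{p+1}\dots w^\nu_{|w^\nu|}}(x).
$$
This is the point at which the $p$-th map of the composition $f_{w^\nu}(x)$ is evaluated. Let $\bar y_{\nu,p}$ be the corresponding point for $\bar f$.

\begin{Lemma}\label{l.isolate}
Let $N$ be large, let $x\in I$, and suppose that $\mathbf w$ is not repetitive. Then there are a position $(\nu,p)$, with letter $a$, and an integer $h\in[-2,2^j]$ such that for all values of the coefficients of level $j$
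$$
2^jy_{\nu,p}-h\in[1,3],
$$
while $2^jy_{\nu',p'}-h\notin[0,4]$ for every other position $(\nu',p')$ with letter $a$.
\end{Lemma}

\begin{proof}
Say that two distinct positions \emph{interfere} if they have the same letter and their points $\bar y$ are at distance at most $5\cdot2^{-j}$.

If a position has $\ell$-word $au$, then its point $\bar y$ lies in $\bar f_u(I)$. By (\ref{e.sep}) and (\ref{e.scales}), two positions with the same letter and different $\ell$-words have points more than $10\cdot2^{-j}$ apart. So a unique block can interfere only with late positions, and each late position interferes with at most one unique block. There are more than $2k\ell$ unique blocks and at most $2k\ell$ late positions. Hence some unique block $(\nu,p)$ interferes with no position.

Choose $h$ with $|2^j\bar y_{\nu,p}-h-2|\le1/2$. Every other position with the same letter satisfies $|2^j\bar y_{\nu',p'}-h-2|>4$. By (\ref{e.close}), replacing $\bar y$ by $y$ changes these quantities by less than $1/2$.
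\end{proof}

The next statement is our version of the derivative estimate from \cite{GN}.

\begin{Lemma}\label{l.trans}
In the setting of Lemma \ref{l.isolate}, assume that all the words have length $O(N)$, and put $w=w^\nu$. Let $z=t_{a,j,h}$ vary in $[-1,1]$, with all the other coefficients fixed arbitrarily. Then $f_{w^{\nu'}}(x)$ and $f'_{w^{\nu'}}(x)$ do not depend on $z$ for $\nu'\ne\nu$. Moreover, there are numbers
$$
\Lambda_1\gtrsim2^{-j^2}\|\bar f_w'\|,\qquad \Lambda_2=2^{j-j^2-1},
$$
independent of $z$, such that for all $r\ge1$
\begin{align}
|\partial_zf_w(x)|&\ge\Lambda_1,&|\partial_z^rf_w(x)|&\lesssim\Lambda_1,\label{e.t1}\\
\big|\partial_z\log|f_w'(x)|\big|&\ge\Lambda_2,&\big|\partial_z^r\log|f_w'(x)|\big|&\lesssim\Lambda_2.\label{e.t2}
\end{align}
\end{Lemma}

\begin{proof}
The coefficient $z$ affects only $f_a$, and only on the support of $\psi(2^j\cdot-h)$. By Lemma \ref{l.isolate}, at every position other than $(\nu,p)$ the map being applied coincides, near the point where it is applied, with the same map for $z=0$. This proves the first claim.

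Write $w=uav$ with $|u|=p-1$. For the same reason, $y=f_v(x)$ and $f_v'(x)$ do not depend on $z$, and the outer composition $f_u$ can be replaced by the map $F$ that equals $f_u$ for $z=0$. Since $2^jy-h\in[1,3]$, we have
$$
f_a(y)=Y+\beta z,\qquad f_a'(y)=d+2^{j-j^2}z,
$$
where $Y$, $d$, and $\beta\in[2^{-j^2},3\cdot2^{-j^2}]$ do not depend on $z$. Thus
\begin{align*}
f_w(x)&=F(Y+\beta z),\\
\log|f_w'(x)|&=\log|F'(Y+\beta z)|+\log|d+2^{j-j^2}z|+\log|f_v'(x)|.
\end{align*}
By (\ref{e.dist}), the first line gives (\ref{e.t1}) with $\Lambda_1=\beta\min_I|F'|$. Here $\min_I|F'|\asymp\|\bar f_u'\|\ge\|\bar f_w'\|$.

In the second line we have $\kappa\le|d+2^{j-j^2}z|<1$. So the middle term has first derivative of modulus at least $2^{j-j^2}$, and all its derivatives are $O(2^{j-j^2})$. All the derivatives of the first term are $O(2^{-j^2})$ by (\ref{e.dist}). This gives (\ref{e.t2}) for large $N$.
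\end{proof}

We can now estimate the moments.

\begin{Lemma}\label{l.moment}
Fix positive integers $k,L$ and numbers $D\ge1$, $\eta\in(0,1)$. Let $x\in I$ and $|\sigma|\le L$. Let $\W$ be a set of words of length at most $LN$, let $q$ be a $D$-weight, and suppose that
$$
\|\bar f_w'\|^\sigma\le V\,q(w)^{1/2}\quad\text{for all }w\in\W.
$$
Consider the sum $S=\sum_{w\in\W}|f_w'(x)|^\sigma e^{i\Phi_w}$ in one of the following two cases:
\begin{itemize}
\item[(A)] $\Phi_w=-\xi f_w(x)$, where $|\xi|\ge R$, and $\|\bar f_w'\|\ge R^{-1+\eta}$ for all $w\in\W$;
\item[(B)] $\Phi_w=b\log|f_w'(x)|$, where $|b|\ge R$.
\end{itemize}
Assume that $x,\sigma,\W,q,V,\xi,b$ do not depend on the coefficients of level $j$. Then
$$
\mathbb E_j|S|^{2k}\le R\,V^{2k}
$$
for all $N\ge N_0(\K,k,L,D,\eta)$.
\end{Lemma}

\begin{proof}
Expand $|S|^{2k}=\sum_{\mathbf w\in\W^{2k}}G_{\mathbf w}e^{i\Phi_{\mathbf w}}$, where
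$$
G_{\mathbf w}=\prod_\nu|f_{w^\nu}'(x)|^\sigma\lesssim V^{2k}\prod_\nu q(w^\nu)^{1/2},\qquad
\Phi_{\mathbf w}=\sum_\nu(-1)^\nu\Phi_{w^\nu}.
$$
Apply Proposition \ref{p.count} with $M=2kLN$. Since $\ell\asymp N^{1/3}$, the repetitive collections contribute at most
$$
V^{2k}\,2^{O(N^{2/3}\log N)}=V^{2k}R^{o(1)}.
$$

Suppose that $\mathbf w$ is not repetitive. Integrate first in the variable $z$ from Lemma \ref{l.trans}. Set $\Lambda=|\xi|\Lambda_1$ in case (A) and $\Lambda=|b|\Lambda_2$ in case (B). In both cases $\Lambda\ge R^{\eta/2}$, by (\ref{e.scales}). The function $\phi=\Phi_{\mathbf w}/\Lambda$ satisfies $|\phi'|\ge1$ and $|\phi^{(r)}|\lesssim1$ for all $r\ge1$. Also, (\ref{e.t2}) gives $|\partial_z^rG_{\mathbf w}|\lesssim G_{\mathbf w}\lesssim V^{2k}$. With $Tv=(v/\phi')'$, repeated integration by parts yields
$$
\left|\int\chi\,G_{\mathbf w}\,e^{i\Lambda\phi}\,dz\right|\le\Lambda^{-r}\int|T^r(\chi G_{\mathbf w})|\,dz\lesssim R^{-r\eta/2}V^{2k}.
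$$
This bound is uniform in the remaining coefficients. The number of collections is at most $m^{2k(LN+1)}$, which is $R^{O(1)}$. Choosing $r$ large, we see that the non-repetitive collections contribute at most $V^{2k}$ for large $N$.
\end{proof}

We will apply Lemma \ref{l.moment} in the following way. Fix $\e>0$ and $A>0$. Suppose that for each $N$ we select at most $R^A$ sums as in the lemma, with the same $L,D,\eta$, using only the frozen coefficients. By Markov's inequality, the probability that one of them satisfies $|S|>R^\e V$ is at most $R^{A+1-2k\e}$. For large $k$ this is summable in $N$. By the Borel--Cantelli lemma, almost surely
\begin{equation}\label{e.as}
|S|\le R^\e V\quad\text{for all large $N$ and all the selected sums.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.1}]
Fix $\e\in(0,1)$. Let $\W$ be the set of words $w$ such that $\|\bar f_w'\|\le R^{-1+\e}$ and no proper prefix of $w$ has this property. Every infinite sequence has exactly one prefix in $\W$. For $w\in\W$ we have $\|\bar f_w'\|\asymp R^{-1+\e}$ and $|w|\le LN$, with $L$ depending only on $\K$. Consider
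$$
S(x,\sigma,\xi)=\sum_{w\in\W}|f_w'(x)|^\sigma e^{-i\xi f_w(x)},\qquad x\in I,\quad 0\le\sigma\le1,\quad R\le|\xi|\le2R.
$$
By (\ref{e.weight}), $q(w)=\|\bar f_w'\|^{\bar\delta}$ is a $D$-weight. So case (A) of Lemma \ref{l.moment} applies with $\eta=\e/2$ and
$$
V\asymp R^{-(1-\e)(\sigma-\bar\delta/2)}.
$$

There is $A_0\ge1$, independent of $N$, such that the first partial derivatives of $S$ are bounded by $R^{A_0}$, and $V\ge R^{-A_0}$. Apply (\ref{e.as}) to the points $(x,\sigma,\xi)$ of a grid of mesh $R^{-3A_0}$. Passing to the nearest grid point changes $S$ by $O(V)$ and $V$ by a bounded factor. Hence, almost surely, for all large $N$ we have
\begin{equation}\label{e.S}
|S(x,\sigma,\xi)|\lesssim R^{\e-(1-\e)(\sigma-\bar\delta/2)}
\end{equation}
for all $(x,\sigma,\xi)$ in the range above. In particular, we may take $\sigma=\delta$, although $\delta$ depends on the coefficients of level $j$.

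The set $C_f$ is the disjoint union of the sets $f_w(C_f)$, $w\in\W$. The change of variables formula for Hausdorff measure gives
$$
\widehat{\mu_f}(\xi)=\sum_{w\in\W}\int e^{-i\xi f_w(x)}|f_w'(x)|^\delta\,d\mu_f(x)=\int S(x,\delta,\xi)\,d\mu_f(x).
$$
By (\ref{e.pressure}), $\bar\delta\to\delta$ as $N\to\infty$. So (\ref{e.S}) implies that $|\widehat{\mu_f}(\xi)|\le R^{-\delta/2+2\e}$ for $R\le|\xi|\le2R$ and all large $N$. It remains to let $\e$ run through a sequence that tends to zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.2}]
Let $f$ satisfy the conclusion of Theorem \ref{t.1}, and choose $\alpha$ with $1-\delta<\alpha<\dim_HK$. By Frostman's lemma and the Fourier representation of energy \cite[Chapters 2 and 3]{Mat}, the set $K$ carries a probability measure $\omega$ with $\int|\widehat\omega(\xi)|^2|\xi|^{\alpha-1}d\xi<\infty$. Since $|\widehat{\mu_f}(\xi)|^2=O(|\xi|^{\alpha-1})$, the convolution $\omega*\mu_f$ has a density in $L^2$. It is supported in $K+C_f$, so this set has positive Lebesgue measure.
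\end{proof}

\begin{proof}[Proof of Theorem \ref{t.2}]
Fix $\e\in(0,1)$ and a positive integer $L$, and put $\Theta=e^{P(2\varphi)/2}$. Order the words of length $n$ according to the left to right order of the intervals $f_w(I)$. In part (b) this order is the same for all $f\in\K$, because $\K$ is connected. We claim that almost surely, for all large $N$,
\begin{equation}\label{e.seg}
\Big|\sum_{w\in\W}e^{\varphi_w(x)+ib\tau_w(x)}\Big|\lesssim R^\e\Theta^n
\end{equation}
whenever $x\in I$, $R\le|b|\le2R$, $n\le LN$, and $\W$ is an initial segment of $\A^n$. In part (b) the claim is for all $|\sigma|\le L$.

In part (b) the sum in (\ref{e.seg}) is the one from case (B) of Lemma \ref{l.moment}. Take
$$
q(w)=\|\bar f_w'\|^{2\sigma}e^{-|w|P_{\bar f}(2\sigma)},\qquad V=e^{nP_{\bar f}(2\sigma)/2}.
$$
By (\ref{e.pressure}) we have $V\asymp\Theta^n$. The number of pairs $(n,\W)$ is $R^{O(1)}$. The derivatives of the sum in $(x,\sigma,b)$ are $R^{O(1)}$, and so is $1/V$. Hence (\ref{e.seg}) follows from (\ref{e.as}) by the grid argument used in the proof of Theorem \ref{t.1}.

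In part (a) the system $f$ is fixed and $\tau=\tau^0+g$. Take $\K=\{f\}$ and $\bar f=f$, and define $j$ and $\ell$ as before. By bounded distortion, $q(w)=\|e^{2\varphi_w}\|\,e^{-|w|P(2\varphi)}$ is a $D$-weight, and $e^{\varphi_w(x)}\le\Theta^nq(w)^{1/2}$ for $|w|=n$. Expand the $2k$-th moment of the sum in (\ref{e.seg}). By Proposition \ref{p.count}, the repetitive collections contribute at most $R^{o(1)}\Theta^{2kn}$.

For any other collection, Lemma \ref{l.isolate} provides a coefficient $z$ that enters the Birkhoff sums $\tau_{w^\nu}(x)$ at exactly one position. As a function of $z$, the corresponding term is a constant of size $O(\Theta^{2kn})$ times $e^{\pm ib\beta z}$, with $\beta\ge2^{-j^2}$. Since $\widehat\chi$ decays rapidly, the mean of this term is $O(R^{-r}\Theta^{2kn})$ for every $r$. So the conclusion of Lemma \ref{l.moment} holds with $V=\Theta^n$, and (\ref{e.seg}) follows as in part (b).

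The rest of the proof is deterministic and is common to both parts. For $u\in C^1(I)$ we have
$$
u(f_w(x))=u(1)-\int_0^1u'(y)\,\mathbf 1_{\{f_w(x)\le y\}}\,dy,
$$
and $\{w\in\A^n:f_w(x)\le y\}$ is an initial segment. So (\ref{e.seg}) gives
\begin{equation}\label{e.sup}
\|\LL_b^nu\|\lesssim R^\e\Theta^n\|u\|_{C^1},\qquad n\le LN.
\end{equation}

Next, $(\LL_bu)'=\mathcal Mu'+\mathcal Nu$, where
$$
\mathcal Mv=\sum_ae^{\varphi_a+ib\tau_a}f_a'\cdot v\circ f_a,\qquad
\mathcal Nu=\sum_a(\varphi_a'+ib\tau_a')\,e^{\varphi_a+ib\tau_a}\,u\circ f_a.
$$
Clearly $\|\mathcal Nu\|\lesssim R\|u\|$. The intervals $f_w(I)$, $|w|=n$, are disjoint, so $\sum_{|w|=n}\|f_w'\|^2\lesssim1$. By the Cauchy--Schwarz inequality,
$$
\|\mathcal M^nv\|\le\Big(\sum_{|w|=n}\|e^{2\varphi_w}\|\Big)^{1/2}\Big(\sum_{|w|=n}\|f_w'\|^2\Big)^{1/2}\|v\|\lesssim\Theta^n\|v\|.
$$
Now use (\ref{e.sup}) and the identity
$$
(\LL_b^nu)'=\mathcal M^nu'+\sum_{p=0}^{n-1}\mathcal M^{n-1-p}\mathcal N\LL_b^pu.
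$$
For large $N$ they give
$$
\|\LL_b^n\|_{C^1\to C^1}\le R^{1+2\e}\Theta^n,\qquad n\le LN.
$$
An arbitrary $n$ is a sum of at most $1+n/(LN)$ integers not exceeding $LN$. Since $R=2^N\le|b|$, we conclude that
$$
\|\LL_b^n\|_{C^1\to C^1}\le|b|^{1+2\e}\big(2^{(1+2\e)/L}\,\Theta\big)^n\qquad\text{for all }n\ge0
$$
and all sufficiently large $|b|$. Letting $\e\to0$ and $L\to\infty$ along sequences, we obtain (\ref{e.gap}). This completes the proof of Theorem \ref{t.2}.
\end{proof}

\end{document}
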